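\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ff}{\mathcal F}
\newcommand{\g}{\mathcal G}
\newcommand{\aaa}{\mathcal A}
\newcommand{\one}{\mathbf 1}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}

\title{A nearly sharp threshold in the $t$-intersection theorem for permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $t\ge1$ and every $n\ge 2t+8$ a $t$-intersecting family of permutations of $[n]$ has at most $(n-t)!$ members, with equality only for cosets of the stabilizer of $t$ points. The statement is false for $n=2t$, $t\ge4$. It confirms the conjecture of Ellis, Friedgut and Pilpel in this range, where previous results for general $t$ required $n\ge 400t$ or $n$ larger than an unspecified constant. We also prove the two-family version for $n\ge\frac52t+8$, which was known for $n\ge400t$. The proof uses an explicit positive definite function on the symmetric group, built from an $\mathfrak{sl}_2$-action on partitions.
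\end{abstract}
\maketitle

\section{Introduction}
Put $[n]=\{1,\ldots,n\}$. Erd\H os, Ko and Rado \cite{EKR} showed that, for large $n$, a family of $k$-subsets of $[n]$ with all pairwise intersections of size at least $t$ has at most $\binom{n-t}{k-t}$ members. Wilson \cite{W} proved this for all $t$ in the exact range $n\ge(t+1)(k-t+1)$ by an eigenvalue argument, and Ahlswede and Khachatrian \cite{AK} found the maximum for all remaining $n$.

This paper concerns the same question for the group $\Sigma_n$ of permutations of $[n]$. Families $\ff,\g\subset\Sigma_n$ are {\it cross $t$-intersecting} if every $\sigma\in\ff$ and every $\tau\in\g$ agree on at least $t$ points, and $\ff$ is {\it $t$-intersecting} if this holds with $\g=\ff$. The natural examples are
$$\aaa_k=\{\sigma\in\Sigma_n:\ \sigma\text{ fixes at least }t+k\text{ points of }[t+2k]\}$$
and their translates $\sigma\aaa_k\tau$. The translates of $\aaa_0$ have size $(n-t)!$ and are called {\it $t$-cosets}. Frankl and Deza \cite{DeF} conjectured that $(n-t)!$ is the maximum for $n\ge n_0(t)$, and Cameron \cite{Cam} conjectured that only $t$-cosets attain it. Both conjectures were proved by Ellis, Friedgut and Pilpel \cite{EFP} and Ellis \cite{E}. The former paper also proposed an answer for all parameters.

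\begin{conj}[\cite{EFP}]\label{conj}
For all $n\ge t\ge 1$, every largest $t$-intersecting family in $\Sigma_n$ is a translate of some $\aaa_k$. In particular, it is a $t$-coset if $n\ge 2t+1$.
\end{conj}

The conjecture is known for all $n$ when $t=1$ \cite{DeF,CK,LM} and $t=2$ \cite{MR,CDFL}. Meagher and Razafimahatratra \cite[Problem 6.2]{MR} single out the range $n\ge2t+1$ as an open problem. For general $t$, Kupavskii and Zakharov \cite{KuZa} proved the conjecture for $t=O(n/\log^2n)$, and Keller, Lifshitz, Minzer and Sheinfeld \cite{KLMS} for $n\ge Ct$. Wen and Lv \cite{WL} showed that one may take $C=400$. Kupavskii \cite{Kup} reached $n>(1+\eta)t$ for $n\ge n_0(\eta)$, and Saengrungkongka \cite{Sae} widened this range. Finally, Keller, Kupavskii, Lifshitz and Sheinfeld \cite{KKLS} proved the conjecture for all $t$ and all $n>n_0$, where $n_0$ is an unspecified absolute constant.

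Our main result removes the assumption that $n$ is large from almost the whole range in which $t$-cosets should be extremal.

\begin{thm}\label{main}
Let $t\ge1$ and $n\ge 2t+8$. If $\ff\subset\Sigma_n$ is $t$-intersecting, then $|\ff|\le(n-t)!$. Equality holds only if $\ff$ is a $t$-coset.
\end{thm}

For $n=2t$ we have $|\aaa_1|=t!+(t-3)(t-2)!$, so for $t\ge4$ the threshold is within $7$ of the best possible. The same proof gives a result for two families. Its conclusion was known for $n\ge400t$ \cite{KLMS,WL} and is not covered by the theorems of \cite{Kup,KKLS}, so it is new for large $n$ as well.

\begin{thm}\label{cross}
Let $t\ge1$ and $n\ge\frac52t+8$. If $\ff,\g\subset\Sigma_n$ are cross $t$-intersecting, then $|\ff||\g|\le(n-t)!^2$. Equality holds only if $\ff=\g$ is a $t$-coset.
\end{thm}

We do not prove Conjecture~\ref{conj} in full. After Theorem~\ref{main} and the results above, any counterexample has $t\ge3$ and $n\le\min\{n_0,2t+7\}$. In Section~\ref{seclimit} we show that our method cannot work for $n=2t+1$, $t\ge3$. We also do not improve the stability results of \cite{Kup,KKLS,WL}.

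The recent progress relies on spread approximations and hypercontractivity. We return instead to the eigenvalue method of \cite{EFP,MR}; see \cite{DLV} for its formulation as a linear program. What is new is an explicit solution of that program close to the threshold. Its alternating form is modelled on Wilson's matrix \cite{W}. The raising and lowering operators that we use are a special case of Kerov's operators \cite{Ok}, and also appear in the work of Proctor \cite{Pr}.

\section{Proofs of Theorems~\ref{main} and~\ref{cross}}
Put $m=n-t$ and $(n)_t=n!/m!$. Except in Section~\ref{seclimit}, we assume that $t\ge1$ and $m\ge t+8$, so that $m\ge9$. For a partition $\lambda\vdash n$, let $\chi^\lambda$ be the corresponding irreducible character and $f^\lambda$ its degree. Both theorems follow from the next one.

\begin{thm}\label{cert}
There is a real class function $\chi=\sum_{\lambda\vdash n}u_\lambda f^\lambda\chi^\lambda$ such that the following holds.
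\begin{itemize}
\item[(i)] $\chi(\mathrm{id})=n!$, and $\chi(\sigma)=0$ for each $\sigma\ne\mathrm{id}$ with at least $t$ fixed points;
\item[(ii)] $u_{(n)}=(n)_t$, and $u_\lambda=0$ for all other $\lambda$ with $\lambda_1\ge m$;
\item[(iii)] $u_\lambda>0$ whenever $\lambda_1<m$;
\item[(iv)] if $m\ge\frac32t+8$, then $u_\lambda<2$ whenever $\lambda_1<m$.
\end{itemize}
\end{thm}

\subsection{Sketch of the proof}
The regular character satisfies (i) and has $u_\lambda=1$ for all $\lambda$. We subtract from it a correction that vanishes on $\Sigma_m$.

First, we index characters by the part $\mu$ of the diagram below the first row. Condition (ii) prescribes the correction for $|\mu|\le t$. Vanishing on $\Sigma_m$ becomes a difference equation of order $t$, which we solve by Lagrange interpolation. We use only those $\mu$ that fit in an $m\times m$ square. This keeps (ii) exact and damps diagrams with a long row or column.

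Second, we compare the correction with $f^\lambda$. For $\lambda_1=m-\ell$ and bounded $\ell$ their ratio is of order at most about $1/\ell!$. The delicate case is $\ell=2$, where the margin is of order $1/m$.

Last, Theorem~\ref{cert} gives the upper bounds. In the case of equality it also determines the number of members of $\ff$ of each cycle type, and this forces $\ff$ to be a coset.

\subsection{Preliminaries}
The facts on symmetric functions and tableaux used below can be found in \cite[Chapter I]{Mac}. We identify a partition with its diagram. The box in row $i$ and column $j$ has {\it content} $c=j-i$. We write $f^{\lambda/\nu}$ for the number of standard tableaux of shape $\lambda/\nu$, so that $\sum_{\nu\vdash j}f^\nu f^{\lambda/\nu}=f^\lambda$ for $j\le|\lambda|$.

For $\mu\vdash k$ and $x\ge\mu_1$, let $(x,\mu)$ be the partition obtained by putting a row of length $x$ on top of $\mu$. The hook length formula gives
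\begin{equation}\label{hook}
f^{(x,\mu)}=\binom{x+k}k f^\mu\rho_x(\mu),\qquad\text{where }\ \rho_x(\mu)=\prod_{\square\in\mu}\frac{x-c}{x+1-c}.
\end{equation}
If $\lambda$ has at most $L$ rows and $\beta_i=\lambda_i+L-i$ for $i\in[L]$, then
\begin{equation}\label{frob}
\frac{f^\lambda}{|\lambda|!}=\frac{\prod_{i<j}(\beta_i-\beta_j)}{\prod_i\beta_i!}.
\end{equation}
The hook lengths in row $a$ are the numbers $\beta_a-x$, where $0\le x<\beta_a$ and $x$ is not one of the $\beta_i$.

We identify $\chi^\lambda$ with the Schur function $s_\lambda$. The regular character becomes $p_1^n$. Restriction from $\Sigma_n$ to $\Sigma_{n-1}$ becomes the derivation $D=\partial/\partial p_1$, and $Dh_r=h_{r-1}$. We also let $D$ act on formal linear combinations of partitions: $D\mu$ is the sum of all partitions obtained from $\mu$ by removing a box. For such a combination $g$, we denote by $g(\mu)$ the coefficient of $\mu$. Inequalities between combinations are coefficientwise.

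For an integer sequence $\alpha$ put $s_\alpha=\det(h_{\alpha_i-i+j})$, and define a linear map by $\Psi_n(\mu)=s_{(n-|\mu|,\mu)}$. Differentiating the determinant row by row, we get
\begin{equation}\label{inter}
D\Psi_n=\Psi_{n-1}(1+D).
\end{equation}
If $\mu$ has $r$ rows and $|\mu|>n+r$, then the first row of the determinant vanishes and $\Psi_n(\mu)=0$. In general, reordering the rows shows that $\Psi_n(\mu)$ is zero or a Schur function up to sign. More precisely, the coefficient of $s_\lambda$ in $\Psi_n(g)$ is
\begin{equation}\label{straight}
\sum_{a\ge1}(-1)^{a-1}g(\lambda^{(a)}),\qquad \lambda^{(a)}:=(\lambda_1+1,\ldots,\lambda_{a-1}+1,\lambda_{a+1},\lambda_{a+2},\ldots).
\end{equation}
Here $\lambda$ is padded with zeros.

\subsection{The construction}
Let $W_k$ be the span of the partitions of $k$ that fit in the $m\times m$ square. Define $U\nu=\sum_\mu(m^2-c^2)\mu$, where $\mu$ is obtained from $\nu$ by adding a box and $c$ is the content of that box. A partition can leave the square only through a box of content $\pm m$, so $U$ maps $W_k$ to $W_{k+1}$. We have
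\begin{equation}\label{comm}
DU-UD=m^2-2k\quad\text{on }W_k.
\end{equation}
Indeed, the off-diagonal terms cancel. The diagonal term is the sum of $m^2-c^2$ over the addable boxes minus the same sum over the removable boxes. This equals $m^2$ for the empty partition. Adding a box changes it by the second difference of $m^2-c^2$, which is $-2$.

For $1\le k\le n+m$, let $V:W_{k-1}\to W_k$ be the operator $U/(m^2-k)$. Its entries are nonnegative. For $0\le k\le t+2$ put
$$d_k=\sum_{\mu\vdash k}f^{(n-k,\mu)}\mu\in W_k.$$
Put $g_0=d_0-(n)_t\varnothing$ and $g_j=d_j$ for $1\le j\le t$. For $k=t+\ell$ with $1\le\ell\le2m$, define
\begin{equation}\label{defg}
g_k=(-1)^\ell\sum_{j=0}^t\frac{V^{k-j}g_j}{(\ell-1)!\,(t-j)!\,(k-j)}.
\end{equation}

\begin{lem}\label{kernel}
For $0\le k\le2m$ we have $\sum_{i=0}^t\binom tiD^ig_{k+i}=0$.
\end{lem}
\begin{proof}
Take $b\le t$ and $v_b\in W_b$ with $Dv_b=0$. For $b<k\le n+m$ put
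$$v_k=\frac{Uv_{k-1}}{(k-b)(m^2-k-b+1)}.$$
The denominator is positive, because $k+b\le4m-16$. By \eqref{comm} and induction, $Dv_k=v_{k-1}$. We call $(v_k)$ a {\it string starting at $b$}.

Every $w\in W_j$ with $j\le t$ is a sum of elements of strings. Indeed, by induction $Dw$ is a sum of elements $v_{j-1}$, and then $w-\sum v_j$ lies in the kernel of $D$. We decompose $g_0,\ldots,g_t$ in this way. Since \eqref{defg} is linear, we may treat the parts separately. It suffices to show that each part contributes $(-1)^k\pi(k)v_k$ to $g_k$ for all $k\ge b$, where $\pi$ is a polynomial of degree less than $t$. The sum in the lemma is then a $t$-th finite difference of $\pi$ if $k\ge b$, and vanishes termwise if $k<b$.

Let $L_b,\ldots,L_t$ be the Lagrange basis polynomials for the nodes $b,\ldots,t$. For $b\le j\le t<k=t+\ell$, the definitions give
$$V^{k-j}v_j=\frac{(k-b)!}{(j-b)!}P_j(k)v_k,\qquad P_j(k)=\prod_{i=j+1}^k\frac{m^2-i-b+1}{m^2-i}.$$
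Hence
$$\frac{(-1)^\ell\, V^{k-j}v_j}{(\ell-1)!\,(t-j)!\,(k-j)}=(-1)^{k-j}L_j(k)P_j(k)v_k.$$

If $b\ge1$, then $P_j(k)=\prod_{s=1}^{b-1}\frac{m^2-k-s}{m^2-j-s}$. This is a polynomial in $k$ of degree $b-1$ that equals $1$ at $k=j$. So $\pi=(-1)^jL_jP_j$ has degree $t-1$ and describes the contribution of $v_j$ for all $k\ge b$, including $k\le t$.

All strings with $b=0$ are multiples of the one with $v_0=\varnothing$. The corresponding part of $g_j$ is $\alpha_jv_j$, where $\alpha_j\varnothing=D^jg_j$. For $\nu\vdash j\le t$ we have $f^{(n-j,\nu)/(m)}=\binom tjf^\nu$. Therefore
$$\sum_{j=0}^t\binom tj\alpha_j=\sum_{\lambda\vdash n}f^\lambda f^{\lambda/(m)}-(n)_t=0,$$
because the last sum is the coefficient of $s_{(m)}$ in $D^tp_1^n=(n)_tp_1^m$. The polynomial $(-1)^jL_j$ has leading coefficient $(-1)^t\binom tj/t!$. It follows that $\pi=\sum_j(-1)^j\alpha_jL_j$ has degree less than $t$, and that $\sum_j(-1)^j\alpha_jL_j(k)(k-j)=0$. Since now $P_j(k)=1+\frac{k-j}{m^2-k}$, the total contribution to $g_k$ is $(-1)^k\pi(k)v_k$.
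\end{proof}

Put $g=\sum_{k=0}^{n+m}g_k$, and let $\chi$ be the class function corresponding to $p_1^n-\Psi_n(g)$.

By \eqref{inter}, $D^t\Psi_n(g)=\Psi_m((1+D)^tg)$. The components of $(1+D)^tg$ of degree at most $2m$ vanish by Lemma~\ref{kernel}. The others are annihilated by $\Psi_m$, since all partitions involved have at most $m$ rows. So $\chi$ agrees on $\Sigma_m$ with the regular character of $\Sigma_n$, which proves Theorem~\ref{cert}~(i).

By \eqref{straight},
\begin{equation}\label{ulam}
u_\lambda=1-\frac1{f^\lambda}\sum_{a\ge1}(-1)^{a-1}g(\lambda^{(a)}).
\end{equation}
If $\lambda_1\ge m$, then $\lambda^{(a)}$ does not fit in the square for $a\ge2$, while $|\lambda^{(1)}|\le t$. Thus (ii) follows from the choice of $g_0,\ldots,g_t$.

\subsection{Bounding the correction}
The first lemma is the precise estimate needed for $\lambda_1\ge m-2$.

\begin{lem}\label{step}
For $1\le k\le t+2$ we have $Vd_{k-1}\le\theta_kd_k$, where
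$$\theta_k=\frac k{n-k+1}\cdot\frac{m(m+3)}{m^2-k}.$$
Moreover, $\theta_1\le\ldots\le\theta_{t+2}\le1-\frac1m$.
\end{lem}
\begin{proof}
Fix $\mu\vdash k$ and put $x=n-k+1$, so that $x\ge m-1\ge k$. Let $\nu$ range over the partitions obtained from $\mu$ by removing a box, and let $c$ be the content of that box. The numbers $\pi_\nu=f^\nu/f^\mu$ sum to $1$. Put $\Phi=\binom n{k-1}f^\mu\rho_x(\mu)$. By \eqref{hook},
$$f^{(x,\mu)}=\frac{n+1}k\,\Phi,\qquad f^{(x,\nu)}=\Phi\pi_\nu\Big(1+\frac1{x-c}\Big).$$
The branching rule then gives
$$d_k(\mu)=f^{(x,\mu)}-\sum_\nu f^{(x,\nu)}=\Phi\sum_\nu\pi_\nu\Big(\frac xk-\frac1{x-c}\Big).$$
Comparing term by term, and using $k\le x$ and $x\ge m-1$, we get
$$\frac{(Vd_{k-1})(\mu)}{d_k(\mu)}\le\frac kx\max_c\frac{m^2-c^2}{m^2-k}\cdot\frac{x-c+1}{x-c-k/x}\le\frac kx\max_c\frac{m^2-c^2}{m^2-k}\cdot\frac{m-c}{m-c-2}.$$
Here $c\le k-1\le m-7$, and so
$$\frac{(m^2-c^2)(m-c)}{m-c-2}=m^2+2m+4+2c-c^2+\frac{8(c+1)}{m-c-2}\le m^2+2m+9\le m(m+3).$$
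Finally, $\theta_k$ increases with $k$, and $\theta_{t+2}\le\frac{(m-6)(m+3)}{(m-1)^2}\le1-\frac1m$.
\end{proof}

For $k=t+\ell$, $1\le\ell\le2m$, we rewrite \eqref{defg} as $g_k=(-1)^\ell(g_k^+-g_k^-)$, where
\begin{equation}\label{gpm}
g_k^+=\sum_{s=0}^t\frac{V^{\ell+s}d_{t-s}}{(\ell-1)!\,s!\,(\ell+s)},\qquad g_k^-=\frac\ell k\binom nt\frac{V^k\varnothing}{\ell!}.
\end{equation}
Both are nonnegative. Put
$$z_k=\frac{V^\ell d_t}{\ell!},\qquad E_i=\frac{m(m+1)}{m^2-i}.$$

\begin{lem}\label{zlem}
The following holds for $k=t+\ell$, $1\le \ell\le 2m$.
\begin{itemize}
\item[(i)] $g_k^+\le ez_k$ and $g_k^-\le\min\big\{3,\frac{\ell(t+5)}{5k}\big\}z_k$. In particular, $|g_k|\le3z_k$.
\item[(ii)] For each $\mu\vdash k$ in the square,
$$z_k(\mu)\le\frac{E_{t+1}\cdots E_k}{\ell!}\binom ntf^\mu\rho_m(\mu).$$
If $\mu_1\ge m-1$, then the right-hand side may be multiplied by $6/m$.
\end{itemize}
\end{lem}
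\begin{proof}
Put $r_j=\sum f^\nu\rho_m(\nu)\nu$, summed over all $\nu\vdash j$ in the square. Then $r_0=\varnothing$ and $d_t=\binom ntr_t$. For $j\le h\le n+m$ and $\mu\vdash h$ in the square,
$$(V^{h-j}r_j)(\mu)=\frac{\rho_m(\mu)}{\prod_{i=j+1}^h(m^2-i)}\sum_{\nu\vdash j}f^\nu f^{\mu/\nu}\prod_{\square\in\mu/\nu}(m+c)(m+1-c).$$
Each factor $(m+c)(m+1-c)=m(m+1)-c(c-1)$ lies between $0$ and $m(m+1)$. So $V^{h-j}r_j\le E_{j+1}\cdots E_h\,r_h$, and $j=t$ gives the bound in (ii). If $\mu_1\ge m-1$ and $|\nu|=t$, then $\mu/\nu$ contains the box of content $m-2$. Its factor is $6(m-1)<\frac6m\cdot m(m+1)$, which completes the proof of (ii).

Lemma~\ref{step} gives $V^sd_{t-s}\le d_t$, and hence $g_k^+\le ez_k$. Taking $j=0$, $h=t$ above, we get $g_k^-\le\frac\ell k\kappa z_k$ with $\kappa=E_1\cdots E_t$. We have
$$\ln\kappa\le\frac tm+\frac{t(t+1)}{2(m^2-t)}\le\frac{3t}{2m}.$$
Since $\ell\le2m$, this yields $\frac\ell k\kappa\le\max_{0\le x\le1}\frac{2e^{3x/2}}{2+x}=\frac23e^{3/2}<3$. Also $\ln\kappa\le\frac{3t}{2(t+8)}\le\ln(1+\frac t5)$. The last inequality holds because both sides vanish at $t=0$ and their derivatives satisfy $\frac{12}{(t+8)^2}\le\frac1{t+5}$.
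\end{proof}

\subsection{Comparison with the degrees}
Fix $\lambda\vdash n$ with $\lambda_1<m$, and put $\ell_a=m-\lambda_a+a-1$. Then $1\le\ell_1<\ell_2<\ldots$ and $|\lambda^{(a)}|=t+\ell_a$. If $\mu=\lambda^{(a)}$ fits in the square, then $a\le m+1$ and $\ell:=\ell_a\le2m$. In this case we put
$$M_a=\frac{E_{t+1}\cdots E_{t+\ell}}{\ell!}\binom nt\frac{f^\mu\rho_m(\mu)}{f^\lambda}.$$
Otherwise we put $M_a=0$. By Lemma~\ref{zlem}, $|g(\lambda^{(a)})|\le3M_af^\lambda$ for every $a$.

\begin{lem}\label{prod}
Suppose that $\lambda^{(a)}$ fits in the square. Put $\ell=\ell_a$, $y=\lambda_a$ and $q=(n-ay)/y$. Then
$$M_a\le\Big(\frac43\Big)^{\max\{\ell-7,0\}}\frac1{\ell!}\binom{\ell-1}{a-1}\prod_{i=1}^\ell\frac{t+2+i}i\cdot\frac{q+i}{q+y+i}.$$
If $y=0$, the last fraction is read as $1$.
\end{lem}
\begin{proof}
Put $\mu=\lambda^{(a)}$ and $k=t+\ell$. By \eqref{hook},
$$M_a=Q\prod_{i=1}^\ell\frac{(t+i)E_{t+i}}i,\qquad\text{where }\ Q=\frac{f^{(m,\mu)}/(m+k)!}{f^\lambda/n!}.$$
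Apply \eqref{frob} with a large $L$. The numbers $\beta_i$ for $(m,\mu)$ are those for $\lambda$, with $\beta_a$ replaced by $\beta_a+\ell$, and $\beta_a+\ell-\beta_b=\ell_b$ for each $b$. If $\eta_1,\ldots,\eta_y$ are the hook lengths in row $a$ of $\lambda$, we therefore get
$$Q=\frac{\beta_a!}{(\beta_a+\ell)!}\prod_{b\ne a}\frac{\beta_a+\ell-\beta_b}{|\beta_a-\beta_b|}=\frac1{\ell!}\prod_{j=1}^y\frac{\eta_j}{\eta_j+\ell}\prod_{b<a}\frac{\ell_b}{\ell-\ell_b}.$$
The last product is at most $\binom{\ell-1}{a-1}$, since $\ell_b\le\ell-(a-b)$.

Suppose that $y\ge1$. Each $\eta_j$ equals $y-j+1$ plus a leg length. The leg lengths are nonincreasing in $j$, and their average $q_0$ is at most $q$. So $(\eta_j)$ majorizes $(y-j+1+q_0)$. The function $\ln\frac\eta{\eta+\ell}$ is concave and increasing, and Karamata's inequality gives
$$\prod_{j=1}^y\frac{\eta_j}{\eta_j+\ell}\le\prod_{j=1}^y\frac{j+q}{j+q+\ell}=\prod_{i=1}^\ell\frac{q+i}{q+y+i}.$$

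It remains to bound $hE_h$ for $h=t+i$. If $i\le7$, then $h\le m-1$ and $hE_h=h+\frac{h(m+h)}{m^2-h}\le h+2$. In general $h\le3m-8$, and we claim that $hE_h\le\frac43(h+2)$. The ratio $hE_h/(h+2)$ increases with $h$. At $h=3m-8$ the claim reads $m^3-15m^2+64m-64\ge0$, which holds for $m\ge9$.
\end{proof}

\begin{lem}\label{num}
We have $M_1\le\frac23$ if $\ell_1=3$, and $M_1\le\frac5{24}$ if $\ell_1\ge4$. For every $\ell_1\ge1$ we have $\sum_{a\ge2}M_a<\frac1{12}$.
\end{lem}
\begin{proof}
We may assume that $\lambda^{(a)}$ fits in the square, and use the notation of Lemma~\ref{prod}. Put $R=n-ay$ and $w=\ell-a-5$. From $m=y+\ell-a+1$ and $t\le m-8$ we get
\begin{equation}\label{wR}
t+2\le y+w,\qquad 0\le R\le(2-a)y+2w+4.
\end{equation}
Call an integer $\gamma\ge\max\{w,0\}$ {\it admissible} if $(y+w-\gamma)R\le\gamma y^2$. For such $\gamma$ and $y\ge1$, comparing the coefficients of the powers of $i$ shows that
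$$(y+w+i)(q+i)\le(\gamma+i)(q+y+i).$$
For $y=0$ we simply have $t+2\le\gamma$. Thus, for any admissible $\gamma$,
\begin{equation}\label{adm}
M_a\le\Big(\frac43\Big)^{\max\{\ell-7,0\}}\frac1{\ell!}\binom{\ell-1}{a-1}\binom{\ell+\gamma}\ell.
\end{equation}
When checking admissibility we may assume that $y+w-\gamma\ge0$.

Let $a=1$. If $\ell\le5$, then $w\le-1$, and $\gamma=1$ is admissible because $(y-2)(y+2)\le y^2$. This gives $M_1\le(\ell+1)/\ell!$, as required. If $\ell\ge6$, then $\gamma=w+2=\ell-4\ge2$ is admissible, because
$$(y-2)(y+2\gamma)\le y^2+\tfrac14\gamma y^2\le\gamma y^2.$$
The bound \eqref{adm} is then $\frac{28}{720}$ at $\ell=6$. It decreases with $\ell$, since the ratio of consecutive values is at most $\frac{4(2\ell-2)(2\ell-3)}{3(\ell+1)^2(\ell-3)}<1$.

Let $a\ge2$. Then $0\le R\le2w+4$, so $w\ge-2$. If $w=-2$, then $R=0$ and $\gamma=0$ is admissible. If $w=-1$, then $R\le2$ and $\gamma=1$ is admissible. If $w\ge0$, then $\gamma=w+1$ is admissible, because $R\le4\gamma$ and $4(y-1)\le y^2$.

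For $a=2$ and $\ell=5,6,7$, the bound \eqref{adm} is $\frac1{30}$, $\frac7{144}$ and $\frac1{105}$, respectively. For $a\ge3$, \eqref{wR} gives $y\ge3-w$ and $y\le2w+4$, so $w\ge0$. In all remaining cases we therefore have $\ell\ge8$ and $\gamma=\ell-a-4\ge1$.

The largest atom of the binomial distribution $\mathrm{Bin}(N,\frac13)$ does not increase with $N$, and for $N=9$ it equals $\binom932^6/3^9<0.274$. Hence $\binom{\ell+\gamma}\ell\le0.274\cdot3^\gamma(\frac32)^\ell$. Substituting this in \eqref{adm}, and using $6^\gamma/(\gamma+4)!\le\frac1{20}$, we obtain
$$M_a\le\Big(\frac34\Big)^7\frac{0.274}\ell\cdot\frac{2^{a+4}}{(a-1)!}\cdot\frac{6^\gamma}{(\gamma+4)!}\le0.0074\,\frac{2^{a-1}}{(a-1)!}.$$
In particular, $M_2\le\frac7{144}$ in all cases, and
$$\sum_{a\ge2}M_a\le\tfrac7{144}+0.0074\,(e^2-3)<\tfrac1{12}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{cert}}
Only (iii) and (iv) remain. Let $\lambda=(m-\ell,\mu)$ with $\ell\ge1$, and put $k=t+\ell$. By \eqref{ulam} and Lemmas~\ref{zlem} and~\ref{num},
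$$u_\lambda=1-\frac{g(\mu)}{f^\lambda}+\delta,\qquad|\delta|<\frac14.$$
If $\ell\le2$, then the first row of $\lambda^{(a)}$ has length at least $m-1$ for every $a\ge2$. In this case Lemma~\ref{zlem}~(ii) improves the error bound to $|\delta|<\frac3{2m}$. Note also that $f^\lambda=d_k(\mu)$ when $\ell\le2$.

We first prove (iii).
\begin{itemize}
\item If $\ell\ge4$, then $|g(\mu)|\le\frac58f^\lambda$, so $\frac18<u_\lambda<\frac{15}8$.
\item If $\ell=3$, then $g(\mu)\le g_k^-(\mu)\le z_k(\mu)\le\frac23f^\lambda$, so $u_\lambda>\frac1{12}$.
\item If $\ell=1$, then $g(\mu)\le g_k^-(\mu)\le\frac35z_k(\mu)\le\frac35f^\lambda$, where the last step uses Lemma~\ref{step}. So $u_\lambda>\frac3{20}$.
\item If $\ell=2$, then \eqref{gpm} and Lemma~\ref{step} give
$$g(\mu)\le g_k^+(\mu)\le\Big(1-\frac1m\Big)^2f^\lambda\sum_{s\ge0}\frac1{s!\,(s+2)}=\Big(1-\frac1m\Big)^2f^\lambda.$$
So $u_\lambda>\frac1{2m}-\frac1{m^2}>0$.
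\end{itemize}

Now assume that $m\ge\frac32t+8$. The case $\ell\ge4$ of (iv) was settled above.
\begin{itemize}
\item If $\ell=3$, then in Lemma~\ref{prod} with $a=1$ we have $q\le1$ and $\frac{t+2+i}{y+i}\le\frac{t+5}m\le\frac23$. Thus $M_1\le\frac46(\frac23)^3<\frac5{24}$, and $u_\lambda<\frac{15}8$.
\item If $\ell=2$, then $-g(\mu)\le g_k^-(\mu)\le\frac45z_k(\mu)\le\frac25f^\lambda$, so $u_\lambda<2$.
\item If $\ell=1$, then $-g(\mu)\le g_k^+(\mu)\le(e^\theta-1)f^\lambda$, where
$$\theta=\theta_{t+1}=\frac{(t+1)(m+3)}{m^2-t-1}\le\frac{(2m-13)(m+3)}{3m^2-2m+13}\le\frac23-\frac3{2m}.$$
So $u_\lambda<e^\theta+\frac3{2m}\le e^{2/3}<2$.\qed
\end{itemize}

\subsection{Proofs of Theorems~\ref{main} and~\ref{cross}}
Let $A$ be the symmetric matrix with entries $A_{\sigma,\tau}=\chi(\sigma^{-1}\tau)/n!$, where $\sigma,\tau\in\Sigma_n$. It acts as multiplication by $u_\lambda$ on the $\lambda$-isotypic component of $\mathbb R^{\Sigma_n}$. By Theorem~\ref{cert}~(i), the entry of $A-I$ at $(\sigma,\tau)$ is zero whenever $\sigma$ and $\tau$ agree on at least $t$ points.

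\begin{proof}[Proof of Theorem~\ref{main}]
Let $\phi_\lambda$ be the projection of the indicator $\one_\ff$ to the $\lambda$-isotypic component. Then
$$|\ff|=\langle\one_\ff,A\one_\ff\rangle=\frac{|\ff|^2}{m!}+\sum_{\lambda_1<m}u_\lambda\|\phi_\lambda\|^2.$$
By Theorem~\ref{cert}~(iii), $|\ff|\le m!$.

Assume that $|\ff|=m!$. After a translation we may assume that $\mathrm{id}\in\ff$. The identity above gives $\phi_\lambda=0$ whenever $\lambda_1<m$, and so $\sum_{\sigma\in\ff}\chi^\lambda(\sigma)=0$ for these $\lambda$. Writing $p_\sigma$ for the power sum indexed by the cycle type of $\sigma$, we see that
$$\sum_{\sigma\in\ff}p_\sigma=\sum_\lambda\Big(\sum_{\sigma\in\ff}\chi^\lambda(\sigma)\Big)s_\lambda$$
involves only those $s_\lambda$ with $\lambda_1\ge m$. Every member of $\ff$ has at least $t$ fixed points, so this sum equals $p_1^t\psi$ for some $\psi$ of degree $m$.

Let $\nu$ be lexicographically smallest such that $s_\nu$ occurs in $\psi$, and let $\lambda$ be $\nu$ with $t$ rows of length $1$ appended. Every partition of $m$ contained in $\lambda$ is lexicographically at most $\nu$. So $s_\lambda$ occurs in $p_1^t\psi$, which forces $\nu=(m)$. Thus $\psi$ is a multiple of $m!\,h_m=\sum_{\sigma\in\Sigma_m}p_\sigma$, and the coefficient of $p_1^m$ shows that the two are equal. In other words, $\ff$ has exactly as many members of each cycle type as a point stabilizer $\aaa_0\cong\Sigma_m$.

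Take any $\tau\in\ff$ that moves exactly $m$ points, and let $B$ be the set of these points. A transposition that moves a point outside $B$ differs from $\tau$ at that point and on all of $B$, so it is not in $\ff$. Hence the $\binom m2$ transpositions in $\ff$ are precisely the transpositions of $B$. In particular, $B$ does not depend on $\tau$. By counting, $\ff$ contains all derangements of $B$.

Suppose that some $\sigma\in\ff$ moves a point outside $B$. Since $m\ge4$, Hall's theorem gives a derangement of $B$ that differs from $\sigma$ at every point of $B$. It differs from $\sigma$ in more than $m$ points, a contradiction. Thus $\ff$ is the group of all permutations of $B$, which is a $t$-coset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cross}]
We may assume that both families are nonempty. Normalize the inner product by $1/n!$. Write $\one_\ff=\alpha+\phi$ and $\one_\g=\beta+\psi$, where $\alpha,\beta$ are constants and $\phi,\psi$ have mean zero. By Theorem~\ref{cert}, each eigenvalue of $I-A$ on functions of mean zero either equals $1$ or lies in $(-1,1)$. From $\langle\one_\ff,(A-I)\one_\g\rangle=0$ we get
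$$((n)_t-1)\alpha\beta=\langle\phi,(I-A)\psi\rangle\le\sqrt{\alpha(1-\alpha)\beta(1-\beta)}\le\sqrt{\alpha\beta}\,\big(1-\sqrt{\alpha\beta}\big).$$
Hence $\sqrt{\alpha\beta}\le1/(n)_t$, which is the required bound.

In the case of equality we have $\alpha=\beta$ and $(I-A)\psi=\phi$. Then $I-A$ preserves the norm of $\psi$, so $(I-A)\psi=\psi$. Therefore $\ff=\g$, and Theorem~\ref{main} applies.
\end{proof}

\subsection{The case $n=2t+1$}\label{seclimit}
Let $n=2t+1$ and $m=t+1\ge4$. We show that no class function satisfies Theorem~\ref{cert}~(i) together with $u_{(n)}=(n)_t$ and $u_\lambda\ge0$ for all $\lambda$.

Suppose that one does, and put $c_\lambda=u_\lambda f^\lambda/(n)_t$. Condition (i) says that $\sum_\lambda c_\lambda f^{\lambda/\nu}=f^\nu$ for all $\nu\vdash m$. For $\nu=(m)$ this gives $c_\lambda=0$ whenever $m\le\lambda_1<n$. For $\nu=(m-1,1)$ it then gives $\sum_\mu c_{(m-1,\mu)}f^\mu=m-1$.

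Next, add the equations for $\nu=(m-2,2)$ and $\nu=(m-2,1,1)$. The partition $(m-1,\mu)$ enters with coefficient $(m-1)f^\mu$, with the single exception of $\lambda^*=(m-1,m-1,1)$. For $\lambda^*$ the two skew shapes have $(m-1)(m-3)$ and $m-2$ standard tableaux, which is $m$ fewer in total. Hence
$$(m-1)^2-mc_{\lambda^*}\le f^{(m-2,2)}+f^{(m-2,1,1)}=m^2-3m+1,$$
that is, $c_{\lambda^*}\ge1$. The equation for $\nu=(m-2,2)$ now gives $(m-1)(m-3)\le\frac12m(m-3)$, which is false. Reaching the conjectured threshold $2t+1$ for all $t$ therefore requires an additional idea.

\begin{thebibliography}{99}
\bibitem{AK} R. Ahlswede and L. H. Khachatrian, {\it The complete intersection theorem for systems of finite sets}, European J. Combin. 18 (1997), 125--136.
\bibitem{Cam} P. J. Cameron, {\it Metric and geometric properties of sets of permutations}, in: Algebraic, Extremal and Metric Combinatorics 1986, Cambridge Univ. Press, 1988.
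\bibitem{CK} P. J. Cameron and C. Y. Ku, {\it Intersecting families of permutations}, European J. Combin. 24 (2003), 881--890.
\bibitem{CDFL} G. Chase, N. Dafni, Y. Filmus and N. Lindzey, {\it Uniqueness for 2-intersecting families of permutations and perfect matchings}, arXiv:2210.00245.
\bibitem{DLV} E. DeCorte, D. de Laat and F. Vallentin, {\it Fourier analysis on finite groups and the Lov\'asz theta-number of Cayley graphs}, arXiv:1307.5703.
\bibitem{E} D. Ellis, {\it Stability for $t$-intersecting families of permutations}, J. Combin. Theory Ser. A 118 (2011), 208--227.
\bibitem{EFP} D. Ellis, E. Friedgut and H. Pilpel, {\it Intersecting families of permutations}, J. Amer. Math. Soc. 24 (2011), 649--682.
\bibitem{EKR} P. Erd\H os, C. Ko and R. Rado, {\it Intersection theorems for systems of finite sets}, Quart. J. Math. 12 (1961), 313--320.
\bibitem{DeF} P. Frankl and M. Deza, {\it On the maximum number of permutations with given maximal or minimal distance}, J. Combin. Theory Ser. A 22 (1977), 352--360.
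\bibitem{KKLS} N. Keller, A. Kupavskii, N. Lifshitz and O. Sheinfeld, {\it A complete intersection theorem for large permutation groups}, arXiv:2607.00318.
\bibitem{KLMS} N. Keller, N. Lifshitz, D. Minzer and O. Sheinfeld, {\it On $t$-intersecting families of permutations}, Adv. Math. 445 (2024), 109650.
\bibitem{Kup} A. Kupavskii, {\it An almost complete $t$-intersection theorem for permutations}, arXiv:2405.07843.
\bibitem{KuZa} A. Kupavskii and D. Zakharov, {\it Spread approximations for forbidden intersections problems}, Adv. Math. 445 (2024).
\bibitem{LM} B. Larose and C. Malvenuto, {\it Stable sets of maximal size in Kneser-type graphs}, European J. Combin. 25 (2004), 657--673.
\bibitem{Mac} I. G. Macdonald, {\it Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford Univ. Press, 1995.
\bibitem{MR} K. Meagher and A. S. Razafimahatratra, {\it 2-intersecting permutations}, arXiv:2005.00139.
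\bibitem{Ok} A. Okounkov, {\it $SL(2)$ and $z$-measures}, in: Random Matrix Models and Their Applications, Cambridge Univ. Press, 2001.
\bibitem{Pr} R. A. Proctor, {\it Solution of two difficult combinatorial problems with linear algebra}, Amer. Math. Monthly 89 (1982), 721--734.
\bibitem{Sae} P. Saengrungkongka, {\it Extremal $t$-intersecting families of permutations for large $t$}, arXiv:2605.26051.
\bibitem{WL} J. Wen and B. Lv, {\it Sharp stability for cross $t$-intersecting families of permutations in the linear range}, arXiv:2609.14409.
\bibitem{W} R. M. Wilson, {\it The exact bound in the Erd\H os--Ko--Rado theorem}, Combinatorica 4 (1984), 247--257.
\end{thebibliography}

\end{document}
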